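\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand\les{\lesssim}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\renewcommand\H{\mathbb H}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cA{\mathcal A}
\newcommand\cU{\mathcal U}
\newcommand\cG{\mathcal G}
\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\tp{\tilde\psi}
\newcommand\lan{\langle}
\newcommand\ran{\rangle}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{The optimal scattering bound for equivariant Schr\"odinger maps into $\H^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the scattering norm of an equivariant Schr\"odinger map from $\R^{2+1}$ to $\H^2$ with energy $E$ can be. The supremum of $\|\nabla u\|_{L^4}^4$ over all equivariance classes is comparable to $e^{E/8\pi}-1-E/8\pi$. This size is reached by radial maps. In all other classes we prove the uniform bound $\exp(C\log^3E)$ for large $E$.
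\end{abstract}
\maketitle

\section{Introduction}

Let $\H^2=\{u_3^2-u_1^2-u_2^2=1,\ u_3>0\}$ be the hyperbolic plane, with complex structure $\mathbf J$ and base point $\vec k=(0,0,1)$. A Schr\"odinger map from $\R^{2+1}$ to $\H^2$ is a solution of
\begin{equation}\label{SM}
u_t=\mathbf J\operatorname{tr}\nabla du,\qquad u(0)=u_0.
\end{equation}
The flow conserves the energy $E$, and its dispersion is measured by the scattering norm $S$:
\[
E=\frac12\int_{\R^2}|\nabla u|^2dx,\qquad S(u)=\int_\R\int_{\R^2}|\nabla u|^4\,dxdt.
\]
Neither quantity changes under the scaling $u(t,x)\to u(\lambda^2t,\lambda x)$.

We call a datum \emph{classical} if $u_0-\vec k\in H^s$ for all $s$. Such data have unique local solutions in the same class \cite{DW,Mc}. Small energy solutions with values in the sphere are global by \cite{BIKT1}, and \cite{DS} gives a large data continuation criterion for both targets. Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT3} conjectured that all finite energy solutions of \eqref{SM} are global and scatter. To our knowledge this is open; see \cite{CH1} for recent work on large data criteria. For the sphere, non-scattering solutions below the harmonic map energy were recently constructed in \cite{CH2,W}.

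A map is \emph{$m$-equivariant}, $m\in\Z$, if rotating the domain by an angle $\theta$ rotates the image about $\vec k$ by $m\theta$. Radial maps correspond to $m=0$. For the sphere, the radial class was treated by Gustafson and Koo \cite{GK}, and the class $m=1$ with $E<4\pi$ in \cite{BIKT2}. For $\H^2$ the following is known.

\begin{theo}[\cite{BIKT3}]\label{old}
Let $m\neq0$. Every $m$-equivariant datum in $\dot H^1\cap\dot H^3$ has a global solution, and the flow extends continuously to $m$-equivariant data in $\dot H^1$. These solutions have $S(u)<\infty$ and scatter in the Coulomb gauge.
\end{theo}

The proof is by concentration compactness and gives no explicit bound for $S(u)$. It also excludes the radial class, which is listed as open in \cite{GK,DS}. Our main result gives the optimal bound and covers every class. Set
\[
\Phi(E)=e^{E/8\pi}-1-\frac E{8\pi}.
\]

\begin{theo}\label{MT}
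There is an absolute constant $C$ with the following properties.

i) For every $m\in\Z$, each classical $m$-equivariant datum with energy $E$ has a global solution. It scatters in the Coulomb gauge, and
\[
S(u)\le C\,\Phi(E).
\]

ii) For every $E>0$ there is a classical radial solution with energy $E$ and $S(u)\ge C^{-1}\Phi(E)$.
\end{theo}

The exponential growth occurs only in the radial class.

\begin{theo}\label{Tm}
If $m\ne0$ then, with $C$ independent of $m$,
\[
S(u)\le CE^2(2+E)^{C\log^2(2+E/|m|)}.
\]
\end{theo}

For $m=0$, Theorem \ref{MT} rests on an inequality with sharp constants.

\begin{theo}\label{T0}
Classical radial solutions satisfy
\begin{equation}\label{sharp}
\int_\R\int_{\R^2}\frac{|\nabla u|^2}{|x|^2}\,dxdt\le8\pi^2\big(e^{E/8\pi}-1\big).
\end{equation}
Equality holds for the data
\begin{equation}\label{ext}
u_0=(\sinh\varphi,0,\cosh\varphi),\qquad\varphi=2\log\coth\frac{|x|^2+\delta}2,\qquad\delta>0,
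\end{equation}
whose energies take all values in $(0,\infty)$.
\end{theo}

All the upper bounds persist at the level of the energy. For $m\neq0$ they hold for every solution in Theorem \ref{old}. For $m=0$ they hold for the gauge equation \eqref{sys} with arbitrary $L^2$ data, and all its solutions are global and scatter.

The source of the exponential can be seen in the upper half-plane model. There $u=-8t+i(1+|x|^2)^2$ solves \eqref{SM} and does not disperse. Its energy in the disc of radius $R$ is about $16\pi\log R$. The data \eqref{ext} with small $\delta$ are, up to symmetries, truncations of this solution.

Two questions are not settled here. We do not know whether the bound in Theorem \ref{Tm} can be made polynomial in $E$; we obtain this only for $E\les|m|$. We also do not prove the conjecture without symmetry. Theorem \ref{MT} shows only that a bound in that setting must grow at least like $e^{E/8\pi}$.

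The proofs use no compactness argument. For $m=0$ we use the zero curvature representation with variable spectral parameter that Mikhailov and Yaremchuk \cite{MY} found for the radial Heisenberg model; see also \cite{BZM}. It reduces \eqref{sharp} to an inequality for Krein systems, which is a relative of the strong Szeg\H o theorem (see \cite{De}). For $m\ne0$ we localize a virial identity to each scale, and weight it by a high power of the energy inside that scale. This is a many-particle variant of the interaction Morawetz estimates of \cite{CKSTT,CHVZ,CGT,PV}. As in \cite{CKSTT,Do}, the identity is truncated in frequency, here in the frequency dual to $\log|x|$. The estimate that controls the truncation, Proposition \ref{reg}, plays the role of Dodson's long time Strichartz estimates \cite{Do}.

\subsection{Definitions and notations}
We use polar coordinates $(r,\theta)$ and put $y=\log r$. The spaces $L^p$ refer to the measure $r\,dr=e^{2y}dy$, and $L^p_y$ to $dy$. In $L^pL^q$ the first exponent refers to time. We write $S_I$ for the scattering norm on a time interval $I$, and
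\[
H_k=\partial_r^2+\frac1r\partial_r-\frac{k^2}{r^2}=e^{-2y}(\partial_y^2-k^2).
\]
Convolutions, Fourier transforms and the differences $\Delta_hf=f(\cdot+h)-f$ are taken in $y$. For a kernel $\varphi$ we set $\varphi_N=N\varphi(N\cdot)$. We fix an even $\phi\in C_c^\infty(-1,1)$ with $\phi\ge0$ and $\int\phi=1$. The constants $C$, $c$ and those in $\les$ are absolute. After a reflection of the domain we may assume $m\ge0$. We also assume $E>0$.

\section{The Coulomb gauge and the Cauchy problem}

\subsection{The gauge equations}
We recall the reduction of \cite{CSU,BIKT3}, with enough detail to fix the signs. Let $u$ be a classical $m$-equivariant solution. Choose an equivariant orthonormal frame $(v,\mathbf Jv)$ along $u$ that is parallel along rays. Let $\psi_0,\psi_1,\psi_2$ be the complex coordinates of $\partial_tu,\partial_ru,\partial_\theta u$, and let $D_j=\partial_j+iA_j$ be the covariant derivatives. Then $A_1=0$ and
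\[
D_j\psi_l=D_l\psi_j,\qquad\partial_jA_l-\partial_lA_j=\Im(\bar\psi_j\psi_l).
\]
We normalize the frame by $A_0(\infty,t)=0$. If $d$ is the distance from $u$ to $\vec k$, then $A_2=m\cosh d$ and $|\psi_2|=m\sinh d$. Equation \eqref{SM} reads $\psi_0=i\tau$, where $\tau=\partial_r\psi_1+\psi_1/r+iA_2\psi_2/r^2$.

For $\psi^\pm=\psi_1\pm i\psi_2/r$ these relations give
\begin{equation}\label{comp}
\begin{gathered}
\partial_r\psi_2=iA_2\psi_1,\qquad\partial_rA_2=\frac r4\big(|\psi^-|^2-|\psi^+|^2\big),\\
\partial_rA_0=\Re(\bar\psi_1\tau)=\frac12\Big(\partial_r+\frac2r\Big)\Re(\bar\psi^+\psi^-),\\
\tau=\Big(\partial_r+\frac{1\pm A_2}r\Big)\psi^\pm,\qquad D_0\psi^\pm=i\Big(\partial_r\mp\frac{A_2}r\Big)\tau.
\end{gathered}
\end{equation}
Eliminating $\tau$ and using $A_2^2=m^2+|\psi_2|^2$, we obtain
\begin{equation}\label{sys}
\begin{gathered}
(i\partial_t+H_{m\pm1})\psi^\pm=V^\pm\psi^\pm,\qquad V^\pm=\tfrac12|\psi^\pm|^2+U^\pm,\\
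U^\pm=\pm\frac{2(A_2-m)}{r^2}-\int_r^\infty\Re(\bar\psi^+\psi^-)\frac{ds}s,\qquad
A_2-m=\frac14\int_0^r\big(|\psi^-|^2-|\psi^+|^2\big)s\,ds.
\end{gathered}
\end{equation}
We abbreviate this to $(i\partial_t+H_k)\psi=V\psi$, where $\psi=(\psi^+,\psi^-)$ and $k=m\pm1$ acts componentwise. If $m=0$ the two components coincide, and $\psi$ denotes their common value.

We have $|\nabla u|^2=\frac12(|\psi^+|^2+|\psi^-|^2)$ and $\|\psi^\pm\|_{L^2}^2=E/\pi$. Hence $A_2\le m+E/4\pi$, and so
\begin{equation}\label{conf}
1+d\les L:=\log(2+E/m)\qquad\text{if }m\ge1.
\end{equation}
For classical solutions $\psi$ is smooth on $r\geq0$, and $e^{ik\theta}\psi$ is continuous in time with values in $H^2(\R^2)$; see \cite{BIKT3,GK}. This justifies the computations below.

\subsection{The Cauchy problem}
The two integrals in $U^\pm$ are convolutions in $y$, and they are bounded on $L^2$ by Hardy's inequality. Thus $\|V\|_{L^2}\les\|\psi\|_{L^4}^2$, and \eqref{sys} has the usual mass critical theory; see \cite[Section 3]{BIKT3} and \cite[Proposition 2]{GK}. Namely, each $L^2$ datum has a unique maximal solution in $C_tL^2\cap L^4_{loc}L^4$. On compact subintervals of its lifespan, the solution depends continuously on the datum in these norms. If its $L^4L^4$ norm is finite, then it is global and $e^{-itH_k}\psi(t)$ converges in $L^2$ as $t\to\pm\infty$. This is what we mean by scattering.

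\begin{lema}\label{basic}
Let $u$ be a classical equivariant solution on an interval $I$.

i) If $E\le c(1+m)^{1/3}$, then $S_I\les E^2$.

ii) $\|\psi\|_{L^2L^\infty}^2\les(1+E)(1+S_I)$.

iii) If $I$ is the maximal interval of existence and $S_I<\infty$, then $I=\R$.
\end{lema}

\begin{proof}
i) The kernel of $e^{itH_k}$ has modulus $|J_k(rs/2t)|/2|t|$, and $|J_k|\les(1+|k|)^{-1/3}$ by \cite{La}. The usual proof of the Strichartz estimates therefore gives
\[
\|\psi\|_{L^4L^4}\les(1+m)^{-1/12}E^{1/2}+(1+m)^{-1/6}\|\psi\|_{L^4L^4}^3.
\]
A continuity argument concludes.

ii) Tao \cite{T} proved that the solution of $(i\partial_t+\Delta)f=F$ on $\R^{2+1}$ obeys
\[
\|f\|_{L^2_tL^\infty_rL^2_\theta}\les\|f(t_0)\|_{L^2}+\|F\|_{L^{4/3}_{t,x}}.
\]
Apply this to $e^{ik\theta}\psi$ on at most $1+S_I$ intervals $J$ with $S_J\le1$.

iii) Differentiate \eqref{SM} covariantly and use the Gagliardo--Nirenberg inequalities. This gives the standard estimates
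\[
\frac d{dt}\|\nabla^jdu\|_{L^2}^2\le C_j\|du\|_{L^\infty}^2\|\nabla^jdu\|_{L^2}^2,\qquad j\geq1.
\]
By ii) these norms stay bounded. Since $\int(u_3-1)dx$ is conserved, all Sobolev norms of $u-\vec k$ stay bounded, and the local theory continues the solution.
\end{proof}

\section{Regularity with respect to dilations}

In this section $u$ is a classical solution on a compact interval $I$. We show that the part of $\psi$ which oscillates rapidly in $y$ is almost free. Let $C_*$ be a large absolute constant. If $m\ge1$ we set
\[
X=L^2L^\infty,\qquad X'=L^2L^1,\qquad\ell=C_*(2+E+m).
\]
If $m=0$ we use local versions of these. With $\Omega_i=\{i\le y\le i+1\}$, set
\[
\|f\|_X^2=\sum_{i\in\Z}\|f\|_{L^2L^\infty(\Omega_i)}^2,\qquad\|f\|_{X'}^2=\sum_{i\in\Z}\|f\|_{L^2L^1(\Omega_i)}^2,
\]
\[
\sigma(\psi)=\sup_{r>0}r^2\int_r^\infty|\psi|^2\frac{ds}s,\qquad\ell=C_*\Big(2+\sup_{t\in I}\sigma(\psi(t))\Big).
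\]
In both cases $\|\psi\|_X<\infty$. Note also that $\sigma(\psi)\le\|\psi\|_{L^2}^2$.

\begin{lema}\label{nl}
The nonlinearity $F=V\psi$ satisfies
\[
\|F\|_{X'}\les\ell\|\psi\|_X,\qquad\|\Delta_hF\|_{X'}\les\ell e^{C|h|}\|\Delta_h\psi\|_X.
\]
If $m\ge1$, then at each time
\begin{equation}\label{Vb}
\|V\|_{L^1}\les E,\qquad\|\Delta_hV\|_{L^2}\les e^{|h|}E^{1/2}\|\Delta_h\psi\|_{L^\infty}.
\end{equation}
\end{lema}

\begin{proof}
Let $m\ge1$. The first bound in \eqref{Vb} follows from Fubini's theorem and $0\le A_2-m\le|\psi_2|^2$. The second follows from Hardy's inequality, since $\Delta_h$ commutes with convolutions. To conclude, write $\Delta_hF=V\Delta_h\psi+(\Delta_hV)\psi(\cdot+h)$.

Let $m=0$. Then $\|\psi\|_{L^2(\Omega_i)}^2+\|V\|_{L^1(\Omega_i)}\les\ell$, and on $\Omega_i$
\[
|\Delta_hU|\les e^{|h|}\ell^{1/2}\sum_{i'\ge i}e^{-i'}\|\Delta_h\psi\|_{L^\infty(\Omega_{i'})}.
\]
Also $\|\psi(\cdot+h)\|_{L^1(\Omega_i)}\les e^{|h|}e^i\ell^{1/2}$. The same decomposition of $\Delta_hF$ and Young's inequality in $i$ complete the proof.
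\end{proof}

We measure oscillation at frequency $N$ by
\[
\cK_N^2=\int_I\int_\R\frac{N(1+\xi^2)}{(\xi^2+N^2)^2}(k^2+\xi^2)|\hat\psi|^2\,d\xi dt.
\]
Here $i\xi\hat\psi$ means the transform of $\partial_y\psi\in L^2_y$; this matters only when $k=0$.

For $\varphi\in C_c^\infty(-1,1)$ we have
\begin{equation}\label{conv}
(i\partial_t+H_k)(\varphi_N*\psi)=\varphi_N*F+e^{-2y}a*(k^2-\partial_y^2)\psi,\qquad a(h)=(e^{2h}-1)\varphi_N(h).
\end{equation}
If $\int y\varphi=0$, then $|\hat a(\xi)|\les_\varphi N^{-2}(1+|\xi|)(1+|\xi|/N)^{-10}$. For $N\ge\ell$, Plancherel's theorem then gives
\begin{equation}\label{ab}
\|a*\partial_y\psi\|_{L^2_{t,y}}+\|ka*\psi\|_{L^2_{t,y}}+N^{-1}\|a*(k^2-\partial_y^2)\psi\|_{L^2_{t,y}}\les_\varphi N^{-1/2}\cK_N.
\end{equation}

\begin{prop}\label{reg}
Let $B\ge\|\psi\|_X$ and $\omega(h)=E^{1/2}h^{1/4}+Bh^{3/4}$. There is an absolute constant $N_*\le C_*$ such that, for $|h|\le1$ and $N\ge N_*$,
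\[
\|\Delta_h\psi\|_X\les\ell^4\omega(|h|),\qquad\cK_N\les\ell^5\big(E^{1/2}+BN^{-3/4}\big).
\]
\end{prop}

\begin{proof}
Let $M\ge1$ be the least constant such that $\|\Delta_h\psi\|_X\le M\omega(|h|)$ for $|h|\le1$. It is finite because $\|\Delta_h\psi\|_X\les|h|^{1/2}\|\partial_y\psi\|_{L^2_{t,y}}$.

\emph{Step 1.} We prove that
\begin{equation}\label{st1}
\cK_N^2\les E+\ell M^2\omega(1/N)^2.
\end{equation}
For $N\geq4$ consider the multiplier
\begin{align*}
\mu(\xi)&=(1+C_0N^{-2})\arctan\frac\xi N-\frac12\arctan\frac{2\xi}N\\
&=\int_0^\infty e^{-Nh}\big(1-\cos h\xi+C_0N^{-2}\big)\sin h\xi\,\frac{dh}h.
\end{align*}
It is bounded and holomorphic on $|\Im\xi|\le1$. Let $\mu_0$ be this function with $C_0=0$. Taylor's formula gives
\[
\Im\mu_0(\xi+i)=\frac{3N\xi^2}{(\xi^2+N^2)(4\xi^2+N^2)}+O\Big(\frac N{(\xi^2+N^2)^2}\Big).
\]
Moreover $\Im\arctan\frac{\xi+i}N\gtrsim N/(\xi^2+N^2)$. So for a large absolute constant $C_0$,
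\[
\Im\mu(\xi+i)\gtrsim\frac{N(1+\xi^2)}{(\xi^2+N^2)^2}.
\]
Put $Z=e^y\psi$ and $D=-i\partial_y$. Since $\mu(D)Z=e^y\mu(D-i)\psi$, the equation gives
\[
\frac d{dt}\lan\mu(D)Z,Z\ran_{L^2_y}=\frac1\pi\int\Im\mu(\xi+i)(k^2+\xi^2)|\hat\psi|^2d\xi+2\Im\lan e^yF,\mu(D)Z\ran_{L^2_y}.
\]
The quantity differentiated on the left is $O(E)$. In the last term we insert the integral formula for $\mu$ and use
\begin{gather*}
1-\cos hD=\tfrac12\Delta_h^*\Delta_h,\qquad\sin hD=\tfrac1{2i}(\Delta_h-\Delta_{-h}),\\
\Delta_h(e^yf)=e^y\big(e^h\Delta_hf+(e^h-1)f\big).
\end{gather*}
By Lemma \ref{nl}, the time integral of this term is bounded by a constant times
\[
\ell\int_0^\infty e^{-Nh+Ch}\big(M^2\omega(h)^2+N^{-2}BM\omega(h)\big)\frac{dh}h\les\ell M^2\omega(1/N)^2,
\]
provided that $N\ge N_*$. This proves \eqref{st1}.

\emph{Step 2.} Let $\int\varphi=\int y\varphi=0$, $N\ge\ell^2$ and $v=\varphi_N*\psi$. We prove that
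\begin{equation}\label{st2}
\|v\|_X\les_\varphi N^{-1/4}\big(E^{1/2}+\ell M\omega(1/N)\big).
\end{equation}
By \eqref{conv} we have $(i\partial_t+H_k)v=F_1+e^{-2y}F_2$. By \eqref{ab}, Lemma \ref{nl} and the vanishing moments of $\varphi$,
\[
\|F_1\|_{X'}\les\ell M\omega(1/N),\qquad
N\|v\|_{L^2_{t,y}}+\|\partial_yv\|_{L^2_{t,y}}+\|F_2\|_{L^2_{t,y}}\les N^{1/2}\cK_N.
\]
Let $f$ be the product of $r^{1/2}v$ with a smooth cutoff to a neighborhood of $\Omega_0$. Then $(i\partial_t+\partial_r^2)f=f_1+f_2$ on the line. Here $f_1,f_2$ are supported near $\Omega_0$ and satisfy
\[
|f_1|\les|F_1|,\qquad|f_2|\les|F_2|+|\partial_yv|+N|v|.
\]
On a time interval $J$ with $|J|\le2/N$, the one dimensional $L^4L^\infty$ Strichartz estimate and H\"older's inequality give
\[
\|f\|_{L^2L^\infty}\les N^{-1/4}\Big(\min_{t\in J}\|f(t)\|_{L^2}+N^{-1/4}\|f_1\|_{L^2L^1}+N^{-1/2}\|f_2\|_{L^2L^2}\Big).
\]
If $|I|\ge1/N$, we split $I$ into intervals with $1/N\le|J|\le2/N$, and bound the minimum by $N^{1/2}\|f\|_{L^2(J;L^2)}$. Otherwise we take $J=I$ and use the left endpoint of $I$.

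All the norms involved are invariant under $v\to\lambda v(\lambda r,\lambda^2t)$, so the same argument applies on each $\Omega_i$. Summing the squares over $J$ and $i$ gives
\[
\|v\|_X\les N^{-1/4}\big(E^{1/2}+\cK_N+\|F_1\|_{X'}\big).
\]
Now \eqref{st2} follows from \eqref{st1}.

\emph{Step 3.} Let $\varphi=\phi_2-\phi$ and $N_0\geq\ell^2$. We decompose
\[
\psi=\phi_{N_0}*\psi+\sum_{N=2^jN_0,\ j\ge0}\varphi_N*\psi.
\]
Step 2 applies to both $\varphi$ and $\varphi'$. Therefore, for $|h|\le1$,
\begin{align*}
\|\Delta_h\psi\|_X&\les|h|N_0B+\sum_N\min(1,|h|N)N^{-1/4}\big(E^{1/2}+\ell M\omega(1/N)\big)\\
&\les\big(N_0+\ell N_0^{-1/4}M\big)\omega(|h|).
\end{align*}
Taking $N_0$ to be a large multiple of $\ell^4$ gives $M\les\ell^4$. The bound for $\cK_N$ then follows from \eqref{st1}.
\end{proof}

\section{The radial class}

In this section $m=0$. Then $\tau=\partial_r\psi+\psi/r$, and \eqref{comp} becomes
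\begin{equation}\label{rad}
\partial_t\psi+iA_0\psi=i\partial_r\tau,\qquad\partial_rA_0=\Re(\bar\psi\tau),\qquad A_0=\frac{|\psi|^2}2-\int_r^\infty|\psi|^2\frac{ds}s.
\end{equation}
We study the quantity
\[
\cA_I=\|\psi\|_{L^2_{t,y}}^2=\frac1{2\pi}\int_I\int_{\R^2}\frac{|\nabla u|^2}{|x|^2}\,dxdt.
\]
It controls the scattering norm, with a loss that depends only on the local energy.

\begin{lema}\label{AS}
For classical radial solutions on a compact interval $I$, we have $S_I\les\ell^9(\cA_I+E)$.
\end{lema}

\begin{proof}
Let $B=\|\psi\|_X$ and write $\psi=\phi_N*\psi+(\psi-\phi_N*\psi)$. Proposition \ref{reg} gives
\[
B\les N^{1/2}\cA_I^{1/2}+\ell^4\big(E^{1/2}+N^{-3/4}B\big).
\]
Taking $N$ to be a large multiple of $\ell^6$, we get $B^2\les\ell^8(\cA_I+E)$. Finally $S_I\les\ell B^2$, because $\|\psi\|_{L^2(\Omega_i)}^2\les\ell$.
\end{proof}

\subsection{A trace formula}
Suppose that $\psi(0)\in C_c^\infty(0,\infty)$. Put $\rho=r^2$ and $f(\rho)=\psi(r,0)/4r$. Define $\alpha(\rho,\lambda)$ and $\beta(\rho,\lambda)$ by
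\begin{equation}\label{krein}
-\partial_\rho\beta=i\lambda\beta+f\alpha,\qquad-\partial_\rho\alpha=\bar f\beta,\qquad(\alpha,\beta)=(1,0)\ \text{ for large }\rho.
\end{equation}

\begin{prop}\label{trace}
For all $t\ne0$ in the lifespan of the classical solution,
\[
\int_0^\infty|\psi(r,t)|^2\frac{dr}r=\frac1{2t^2}\int_0^\infty\Big|\beta\Big(\rho,\frac1{4t}\Big)\Big|^2d\rho.
\]
\end{prop}

\begin{proof}
Since $V$ is real, we have $|\frac d{dt}\|\min(r,R)\psi\|_{L^2}|\les\|\partial_r\psi\|_{L^2}$ for all $R$. So $r\psi$ is bounded in $L^2$ on compact time intervals. In particular $\psi$ is continuous in time with values in $L^1(dr)$.

The first two equations in \eqref{rad} say that $\partial_t\cR-\partial_r\cT=[\cR,\cT]$, where
\[
\cR=\frac12\begin{pmatrix}0&\psi\\\bar\psi&0\end{pmatrix},\qquad
\cT=\frac12\begin{pmatrix}iA_0&i\tau\\-i\bar\tau&-iA_0\end{pmatrix}.
\]
Fix $t_0\neq0$ in the lifespan. For $t\ne t_0$ let $\kappa=1/(2(t-t_0))$, and set
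\[
\psi^\sharp=e^{-i\kappa r^2/2}\psi,\qquad\tau^\sharp=e^{-i\kappa r^2/2}(\tau+i\kappa r\psi).
\]
Using $\partial_r(r\psi)=r\tau$, one checks that $(\psi^\sharp,\tau^\sharp,A_0)$ satisfies the same two equations. Let $\cR^\sharp,\cT^\sharp$ be the corresponding matrices. Note that $\cT^\sharp=\cT$ at $r=0$. Define $Y(r,t)$ and $O(t)$ by
\[
\partial_rY=Y\cR^\sharp,\quad Y(0,t)=\mathrm{Id},\qquad\qquad O'=O\,\cT(0,t),\quad O(0)=\mathrm{Id}.
\]
The zero curvature relation gives $\partial_t(OY)=OY\cT^\sharp$.

On compact time intervals $Y$ is bounded, and $\tau$, $r\psi$ and $A_0$ are bounded in $L^2$. On such an interval avoiding $t_0$, it follows that $\cT^\sharp(r,\cdot)\to0$ in $L^1_t$ along a sequence $r\to\infty$. Hence $O(t)Y(\infty,t)$ is constant on each side of $t_0$.

As $t\to t_0$, the Riemann--Lebesgue lemma gives $\sup_r|\int_0^r\psi^\sharp|\to0$, while $\psi^\sharp$ stays bounded in $L^1(dr)$. An integration by parts in the equation for $Y$ then shows that $Y(\infty,t)\to\mathrm{Id}$. We conclude that $O(t_0)=Y(\infty,0)$.

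At $t=0$ we have $\psi^\sharp=e^{i\lambda\rho}\psi$ with $\lambda=1/(4t_0)$. By \eqref{krein}, the second column of $Y(r,0)^{-1}Y(\infty,0)\in SU(1,1)$ has entries $e^{i\lambda\rho}\beta$ and $\alpha$. Therefore
\[
O(t)=\begin{pmatrix}\bar\alpha&\beta\\\bar\beta&\alpha\end{pmatrix}\Big(0,\frac1{4t}\Big).
\]
For real $\lambda$, \eqref{krein} gives $\partial_\rho(\bar\alpha\,\partial_\lambda\alpha-\bar\beta\,\partial_\lambda\beta)=i|\beta|^2$. The lower right entry of the identity $O^{-1}O'=\cT(0,t)$ is thus
\[
\frac i{4t^2}\int_0^\infty|\beta|^2d\rho=-\frac i2A_0(0,t).
\]
Since $\psi(0,t)=0$, the formula for $A_0$ in \eqref{rad} completes the proof.
\end{proof}

\subsection{An inequality for the system \eqref{krein}}
Let $\|\cdot\|$ denote the norm of $L^2(\R,d\lambda/2\pi)$, and set
\[
q(\rho)=\int_\rho^\infty|f|^2,\qquad P(\rho)=1+\int_\rho^\infty\|\beta(\rho')\|^2d\rho'.
\]
Changing variables, and using Proposition \ref{trace} for the last relation, we find
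\begin{equation}\label{dict}
\int_0^\infty q\,d\rho=\frac E{8\pi},\qquad s_0:=\sup_\rho\rho\,q(\rho)=\frac{\sigma(\psi(0))}8,\qquad\cA_I\le4\pi\big(P(0)-1\big).
\end{equation}

\begin{lema}\label{szego}
We have $P(0)\le e^{E/8\pi}$ and $P(0)\les e^{E/8\pi-s_0/4}$.
\end{lema}

\begin{proof}
The functions $\alpha,\beta$ are entire in $\lambda$, and they solve
\[
\beta(\rho)=\int_\rho^\infty e^{i\lambda(\rho'-\rho)}f\alpha\,d\rho',\qquad\alpha(\rho)=1+\int_\rho^\infty\bar f\beta\,d\rho'.
\]
So they are bounded for $\Im\lambda\ge0$. In this half-plane, integration by parts gives
\[
\beta=if/\lambda+O(|\lambda|^{-2}),\qquad\alpha=1+iq/\lambda+O(|\lambda|^{-2}).
\]
By Cauchy's theorem, $\int_\R\Re(\alpha-1)d\lambda=\pi q$. For real $\lambda$ we have $|\alpha|^2-|\beta|^2=1$, that is, $|\beta|^2=|\alpha-1|^2+2\Re(\alpha-1)$. This gives the first of the relations
\begin{equation}\label{sum}
\|\beta\|^2=q+\|\alpha-1\|^2,\qquad\|\alpha-1\|^2\le q\,(P-1).
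\end{equation}
The second is the Cauchy--Schwarz inequality in the formula for $\alpha$. Together they give $-P'\le qP$, and hence $P(0)\le e^{E/8\pi}$.

For the second bound, choose $\rho_0$ with $\rho_0q(\rho_0)=s_0$. Put $\rho_1=\rho_0/2$ and $q_1=q(\rho_1)$. Then
\[
\rho_1q_1\le s_0,\qquad\int_{\rho_1}^{\rho_0}|f|\le s_0^{1/2},\qquad\int_{\rho_1}^{\rho_0}q\ge\frac{s_0}2.
\]
On $[\rho_1,\rho_0]$ we have $\|\beta\|\le q_1^{1/2}+\|\alpha-1\|$ and $\|\partial_\rho\alpha\|=|f|\,\|\beta\|$. Gronwall's inequality and \eqref{sum} give $\|\beta\|^2\le2q_1P(\rho_0)e^{2\sqrt{s_0}}$ there. Thus
\[
P(\rho_1)\le\big(1+2s_0e^{2\sqrt{s_0}}\big)P(\rho_0).
\]
Using $-P'\le qP$ outside $[\rho_1,\rho_0]$, we obtain
\[
P(0)\le\big(1+2s_0e^{2\sqrt{s_0}}\big)e^{E/8\pi-s_0/2}\les e^{E/8\pi-s_0/4}.\qedhere
\]
\end{proof}

\subsection{Explicit solutions}\label{expl}
Let $\Psi(r)=4r/\sinh(r^2+\delta)$. The function $h(\rho)=4/\sinh(\rho+\delta)$ satisfies
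\[
h''=h+h^3/8,\qquad h'=-h\coth(\rho+\delta),\qquad\int_\rho^\infty h^2=16\big(\coth(\rho+\delta)-1\big).
\]
Since $H_1\Psi=r(4\rho h''+8h')$, it follows that
\[
H_1\Psi-4r^2\Psi+8\Psi=\Big(\frac{\Psi^2}2-\int_r^\infty\Psi^2\frac{ds}s\Big)\Psi.
\]
The lens transform now shows that
\[
\psi(r,t)=\frac1{\sqrt{1+16t^2}}\,\Psi\Big(\frac r{\sqrt{1+16t^2}}\Big)\exp\Big(\frac{4itr^2}{1+16t^2}-2i\arctan4t\Big)
\]
solves \eqref{sys}. In \eqref{ext} we have $\partial_r\varphi=-\Psi$. By uniqueness, $\psi$ is the gauge field of the corresponding solution, up to a constant phase. Direct integration gives
\begin{equation}\label{values}
e^{E/8\pi}-1=\frac1{e^{2\delta}-1},\qquad\cA_\R=\frac{4\pi}{e^{2\delta}-1},\qquad S=64\pi^2\int_0^\infty\frac{\rho^2\,d\rho}{\sinh^4(\rho+\delta)}.
\end{equation}
For $\delta\le1$, both $S$ and $\Phi(E)$ are comparable to $\delta^{-1}$. For $\delta\ge1$, both are comparable to $e^{-4\delta}$.

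\section{Virial identities for $m\neq0$}

In this section $m\ge1$, and $u$ is a classical solution on a compact interval $I$. Recall that $\ell=C_*(2+E+m)$ and $L=\log(2+E/m)$. We prove the following.

\begin{prop}\label{vir}
$S_I\le\ell^{CL^2}$.
\end{prop}

Put $B=\ell+\|\psi\|_{L^2L^\infty}$, and let $p\ge3$ be an integer to be chosen later. The constants in $\les$ do not depend on $p$. We write $f\les_*g$ for $f\le\ell^{Cp}g$. A function of time is called \emph{negligible} if its $L^1(I)$ norm is $\les_*B^{7/4}$. Primes denote derivatives in $y$, or in the scale variable $s$ introduced below.

\subsection{The truncated field}
Set $\tp=\phi_B*\psi$, $Z=e^y\psi$ and $z=e^y\tp$. Define
\[
n=|z|^2,\qquad j=2\Im(\bar z\cdot z'),\qquad K=4|z'|^2.
\]
These satisfy
\begin{equation}\label{nj}
j^2\le nK,\qquad(n')^2\le nK,\qquad\|n\|_{L^1_y}\les\ell,\qquad\|n\|_{L^\infty}+\|j\|_{L^1_y}\les\ell B.
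\end{equation}
We also set
\[
b(t)=\|\psi(t)\|_{L^\infty},\qquad\gamma(t)^2=B\int_{|h|\le1/B}\|\Delta_h\psi(t)\|_{L^\infty}^2dh,\qquad\varpi=\min(1,e^{2y}b^2).
\]
Then $\|b\|_{L^2}\le B$ and $|\psi-\tp|+B^{-1}|\tp'|\les\gamma$. Proposition \ref{reg} gives
\begin{equation}\label{tb}
\|\gamma\|_{L^2}+\cK_B\les_*B^{1/4},\qquad
\|\tp'\|_{L^2_{t,y}}^2+\|k\tp\|_{L^2_{t,y}}^2\les\sum_{N_*\le N\le2B}N\cK_N^2\les_*B^2,
\end{equation}
where the sum is dyadic.

Splitting the integral at $e^yb=1$, we find $\int\varpi(|\psi|+|\tp|)dy\les\ell b$. Consequently the error density
\[
\mathfrak e=e^{-2y}|Z-z|\,(|Z|+|z|)\,(\varpi+|Z|^2+|z|^2)
\]
satisfies $\int\mathfrak e\,dy\les\ell b\gamma$, and this is negligible.

Next, the function $\Upsilon=|\tp'|+(\varpi+n)|\tp|$ satisfies
\begin{equation}\label{ups}
\|\Upsilon\|_{L^2L^\infty}\les_*B^{5/4},\qquad\|\Upsilon\|_{L^2_{t,y}}\les_*B.
\end{equation}
Only the term $n|\tp|$ needs comment. On $\Omega_i$ we have
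\[
|z|^3\les\int_{\Omega_i}n(|z'|+|z|)\,dy,\qquad|z|^4\les\int_{\Omega_i}n\,dy\int_{\Omega_i}(K+n)\,dy.
\]
These give $n|\tp|\les\ell(\|\tp'\|_{L^\infty}+b)$ and $\|n\tp\|_{L^2_y}\les\ell(\|\tp'\|_{L^2_y}+b)$, respectively.

By \eqref{conv} with $\varphi=\phi$ and $N=B$,
\[
(i\partial_t+H_k)\tp^\pm=\big(\tfrac12|\tp^\pm|^2+U^\pm\big)\tp^\pm+R^\pm,\qquad R=R_1+R_2.
\]
Here $U$ is the potential of the untruncated field, and
\[
R_1^\pm=\phi_B*(V^\pm\psi^\pm)-\big(\tfrac12|\tp^\pm|^2+U^\pm\big)\tp^\pm,\qquad e^{2y}R_2=k^2a*\psi-(a*\psi')'.
\]
Since $V$ is real, we have componentwise
\[
\Im(\bar\tp R_1)(y)=\Im\int\phi_B(h)\,\overline{\tp(y)}\,\Delta_{-h}V(y)\,\big(\psi(y-h)-\tp(y)\big)\,dh.
\]
So \eqref{Vb}, \eqref{ab} and \eqref{tb} give
\begin{equation}\label{Rb}
\begin{gathered}
\|R_1\|_{L^1}\les\ell\gamma,\qquad\|\Im(\bar\tp\cdot R_1)\|_{L^1}\les\ell\gamma^2,\\
\|a*\psi'\|_{L^2_{t,y}}+\|ka*\psi\|_{L^2_{t,y}}+B^{-1}\|e^{2y}R_2\|_{L^2_{t,y}}\les_*B^{-1/4}.
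\end{gathered}
\end{equation}

\subsection{Local conservation laws}
Define
\begin{align*}
\Pi&=\tfrac12\big(|z^+|^4+|z^-|^4\big)+4|z^+-z^-|^2,&\cU&=K+\Pi-4n+4n'-n'',\\
\cQ&=n|z^+-z^-|^2+2\big(|z^+|^2-|z^-|^2\big)^2,&\cG&=3K+4m^2n+\cQ.
\end{align*}
Note that $n^2/4\le\Pi\les n^2+n$ and $\cG\ge0$.

\begin{lema}\label{cons}
We have
\begin{align}
\partial_tn+(e^{-2y}j)'&=2e^{2y}\Im(\bar\tp\cdot R),\label{c1}\\
e^{2y}\partial_tj+\cU'-\cG&=\epsilon_1'+\epsilon_2+2e^{4y}\Re(\bar R\cdot\tp'-\bar\tp\cdot R'),\label{c2}
\end{align}
where
\[
|\epsilon_1|\les|Z-z|(|Z|+|z|),\qquad|\epsilon_2|\les|Z-z|(|Z|+|z|)(\ell+|Z|^2+|z|^2).
\]
\end{lema}

\begin{proof}
The first identity is immediate. For the second, direct differentiation gives, apart from the terms containing $R$,
\begin{multline*}
e^{2y}\partial_tj+\Big(K-4n+4n'-n''+\frac12\sum_\pm|z^\pm|^4\Big)'\\
=3K+\sum_\pm|z^\pm|^2\Big(4(m\pm1)^2-4+2|z^\pm|^2-2e^{2y}(U^\pm)'\Big).
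\end{multline*}
By \eqref{sys} we have $e^{2y}(U^\pm)'=\pm2A_2'\mp4(A_2-m)+\Re(\bar Z^+Z^-)$. So the right side equals
\[
3K+4m^2n+2\sum_\pm|z^\pm|^4+(8A_2-4A_2')\big(|z^+|^2-|z^-|^2\big)-2n\Re(\bar Z^+Z^-).
\]
Now $-4A_2'=|Z^+|^2-|Z^-|^2$ and $4(A_2^2-m^2)=|Z^+-Z^-|^2$. In particular
\[
8A_2\big(|Z^+|^2-|Z^-|^2\big)=-4\big(|Z^+-Z^-|^2\big)'.
\]
Exchanging $Z$ and $z$ in these expressions produces the errors $\epsilon_1,\epsilon_2$; here we use $A_2\les\ell$. The remaining quartic terms are
\[
2\sum_\pm|z^\pm|^4+\big(|z^+|^2-|z^-|^2\big)^2-2n\Re(\bar z^+z^-)=\cQ.\qedhere
\]
\end{proof}

\subsection{Two localized momenta}
We use the weights
\[
\chi(y)=\frac1{1+e^{4y}},\qquad g=4\chi^2,\qquad\nu=-\chi'=e^{4y}g.
\]
Their derivatives of orders $1\le i\le3$ satisfy $|g^{(i)}|\les\min(g,\nu)$ and $|\nu^{(i)}|\les\nu$. For a function $f$ of $y$ and a weight such as $g$, we write $f_g(s)=\int g(y-s)f(y)\,dy$.

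The energy inside the scale $e^s$ is measured by $\cE(s)=n_\chi(s)$. It satisfies
\[
\cE'=n_\nu\ge0,\qquad|\cE''|\les\cE',\qquad\cE(s)\les\ell\,\varpi(s).
\]
For functions of $s$ we define
\[
\lan f\ran=\int_\R e^{-2s}\cE(s)^pf(s)\,ds.
\]
Let $M(y,s)=\int_{-\infty}^y\nu(y'-s)n(y')\,dy'$, so that $0\le M\le\cE'(s)$. The localized momenta and their averages over all scales are
\[
P_1=(e^{2y}j)_g,\qquad P_2=(Me^{2y}j)_g,\qquad G_1=\lan P_1\ran,\qquad G_2=\lan\cE^{-1}P_2\ran.
\]

\begin{lema}\label{err}
We have $|G_1|+|G_2|\les_*B$. The right sides of \eqref{c1} and \eqref{c2} make negligible contributions to $\dot G_1$ and $\dot G_2$.
\end{lema}

\begin{proof}
Each functional has the form $G=\int wj\,dy$, where $w$ depends only on $n$. So $\dot G=\int(w\,\partial_tj+\vartheta\,\partial_tn)\,dy$, where $\vartheta$ is the variational derivative of $G$ with respect to $n$.

For $G_1$ these coefficients are
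\[
w(y)=\int e^{2(y-s)}g(y-s)\cE^p\,ds,\qquad\vartheta(y)=p\int\chi(y-s)\cE^{p-1}e^{-2s}P_1\,ds.
\]
For $G_2$, replace $\cE^p$ by $\cE^{p-1}M$ in $w$, and $p\cE^{p-1}P_1$ by $(p-1)\cE^{p-2}P_2$ in $\vartheta$. Then add to $\vartheta$ the term
\[
\int\cE^{p-1}\nu(y-s)\int_y^\infty e^{2(y'-s)}g(y'-s)j(y')\,dy'ds.
\]
We have $e^{2y}g(y)\les e^{-2|y|}$, $\nu(y)\les e^{-4|y|}$ and $M\le\cE'\les\cE\les\ell\varpi$. Using also \eqref{nj} and $p\ge3$, we obtain in both cases
\[
|w|\les_*\varpi,\qquad|w'|\les_*\varpi+n,\qquad|\vartheta|\les_*B,\qquad|\vartheta'|\les_*B\varpi+|j|.
\]
In particular $|G|\les_*B$.

After one integration by parts, the right side of \eqref{c2} contributes $\les_*\int(\mathfrak e+e^{2y}|R|\Upsilon)\,dy$. By \eqref{ups} and \eqref{Rb}, the time integral of this is $\les_*B^{5/4}+B^{1/4}B^{5/4}+B^{3/4}B$.

In \eqref{c1}, the term $R_1$ contributes $\les_*B\gamma^2$, whose time integral is $\les_*B^{3/2}$. For $R_2$ we move one derivative onto $\vartheta\tp$. Since $|j||\tp|\les n|\tp'|\les\ell B|\tp'|$, we have $|(\vartheta\tp)'|\les_*B\Upsilon$. By \eqref{tb}, \eqref{ups} and \eqref{Rb}, the time integral of this contribution is
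\[
\les_*B\big(\|\Upsilon\|_{L^2_{t,y}}+\|k\tp\|_{L^2_{t,y}}\big)B^{-1/4}\les_*B^{7/4}.\qedhere
\]
\end{proof}

From now on, relations involving $\dot G_1$, $\dot G_2$ or $\mathfrak e$ are understood modulo negligible terms. We may therefore compute as if the right sides of \eqref{c1} and \eqref{c2} vanished.

We will use two properties of the bracket. First, for $f\ge0$,
\begin{equation}\label{tail}
\lan f_\chi\ran\les\lan f_g\ran,\qquad\lan\cE^{-1}f_\nu\ran\les\lan\cE^{-1}f_{g\nu}\ran.
\end{equation}
Indeed, the weights on the two sides are comparable for $s\ge y$. Since $\cE$ is increasing, the range $s<y$ on the left is dominated by the range $y\le s\le y+1$ on the right.

Second, if $f(s)\ge0$ and $|f'|\les f$, then
\begin{equation}\label{ibp}
\lan\cE^{-1}\cE'f\ran+p\lan\cE^{-2}(\cE')^2f\ran\les p^{-1}\lan f\ran.
\end{equation}
Indeed, integration by parts gives $p\lan\cE^{-1}\cE'f\ran=\lan2f-f'\ran$. The same argument, with $p-1$ and $\cE'f$ in place of $p$ and $f$, bounds the second term.

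We now compare the three nonnegative quantities
\[
\Gamma=\lan(K+n+\cQ)_g\ran,\qquad\Theta=\lan(n^2)_\nu\ran,\qquad\Xi=\lan\cE^{-1}(n^3)_\nu\ran.
\]

\begin{lema}\label{G1}
$\dot G_1\ge(1-C/p)\Gamma-C\Theta$.
\end{lema}

\begin{proof}
Lemma \ref{cons} gives $\partial_t\cE=-e^{-4s}P_1$ and $\partial_tP_1=\cG_g+\cU_{g'}$. Since $e^{2y}g=\sqrt{g\nu}=e^{-2y}\nu$, \eqref{nj} gives
\begin{equation}\label{CS}
e^{-2s}|P_1|\le|j|_{\sqrt{g\nu}}\le(\cE'K_g)^{1/2}.
\end{equation}
The term in $\dot G_1$ where the derivative falls on $\cE^p$ is therefore at least
\[
-\int e^{-2s}(\cE^p)'K_g\,ds=-\lan2K_g+K_{g'}\ran.
\]
Hence
\[
\dot G_1\ge\big\lan(K+4m^2n+\cQ)_g+(\cU-K)_{g'}\big\ran.
\]
Moving the derivatives in $\cU-K$ onto the weight, we get $|(\cU-K)_{g'}|\les(n^2)_\nu+\cE'$. Finally, by \eqref{tail},
\[
\lan\cE'\ran=\frac2{p+1}\lan\cE\ran\les\frac\Gamma p.\qedhere
\]
\end{proof}

\begin{lema}\label{G2}
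$\dot G_2\ge c\,\Xi-Cp^{-1}(\Gamma+\Theta)$.
\end{lema}

\begin{proof}
Fix $s$, and evaluate all weights at $y-s$. We have $\partial_yM=\nu n$ and
\[
\partial_tM=-\nu e^{-2y}j+\int_{-\infty}^y\nu'e^{-2y'}j\,dy'.
\]
Therefore
\[
\partial_tP_2=\int gM\cG+\int g\nu\,(n\,\cU-j^2)+\int g'M\cU+\int ge^{2y}j\int_{-\infty}^y\nu'e^{-2y'}j.
\]
Put $f=(K+n)_g+(n^2)_\nu$, so that $|f'|\les f$. Since $\sup_ygn\les(K+n)_g$, we have
\begin{equation}\label{aux}
(n^2)_{g\nu}\les\cE'f.
\end{equation}

The first term in $\partial_tP_2$ is nonnegative. In the second we use $nK\ge j^2$, $\Pi\ge n^2/4$ and
\[
\int g\nu\,n(4n'-n'')=\int g\nu\,(n')^2+O\big((n^2)_{g\nu}\big).
\]
By \eqref{aux}, the second term is at least $\frac14(n^3)_{g\nu}-C\cE'f$.

The third term is $O(\cE'f)$. For the part $K+\Pi-4n+4n'$ of $\cU$, this follows from $M\le\cE'$ and $|n'|\le K+n$. The remaining part equals $\int(g''M+g'\nu n)n'$, and it is bounded using also \eqref{aux}. The fourth term is $O(\cE'K_g)$ by \eqref{CS}.

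It remains to differentiate the coefficient $\cE^{p-1}$. By \eqref{CS} and $M\le\cE'$, we have $|P_2\,\partial_t\cE|\le(\cE')^2K_g$. Altogether,
\[
\dot G_2\ge\frac14\lan\cE^{-1}(n^3)_{g\nu}\ran-C\lan\cE^{-1}\cE'f\ran-Cp\lan\cE^{-2}(\cE')^2f\ran.
\]
We conclude by \eqref{tail} and \eqref{ibp}.
\end{proof}

The next lemma is where the confinement bound \eqref{conf} enters.

\begin{lema}\label{cf}
Modulo negligible terms, $\lan\cE\cE'\ran\les\lan(n^2)_\chi\ran\les L^2\Gamma$.
\end{lema}

\begin{proof}
Let $q=p+2$. H\"older's inequality and a translation in $s$ give
\[
\lan\cE(\cdot-q)^2\ran=\int\big(e^{-2s}\cE(s)^q\big)^{p/q}\big(e^{-2s}\cE(s-q)^q\big)^{2/q}ds\le e^{-4}\lan\cE^2\ran.
\]
Also $(\cE')^2\le(n^2)_\nu=((n^2)_\chi)'$, so that $(\cE(s)-\cE(s-q))^2\le q\,(n^2)_\chi(s)$. Hence $\lan\cE^2\ran\les q\lan(n^2)_\chi\ran$. Since $\lan\cE\cE'\ran=\frac2q\lan\cE^2\ran$, the first inequality follows.

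For the second, let $Z_1=r\psi_1=(Z^++Z^-)/2$ and $z_1=(z^++z^-)/2$. Write $i\psi_2=-m(\sinh d)\,\mathbf e$ with $|\mathbf e|=1$, and put $\zeta=d\,\mathbf e$. This is a smooth function of $\psi_2$. By \eqref{comp}, where $d>0$ we have
\[
Z_1=d'\mathbf e+(\tanh d)\,\mathbf e',\qquad\zeta'=d'\mathbf e+d\,\mathbf e'.
\]
Where $d=0$ we have $\zeta'=Z_1$. Using \eqref{conf}, we get
\[
|Z_1|^2\le\Re(\bar Z_1\zeta'),\qquad|\zeta'|\les L|Z_1|,\qquad|\zeta|\les L.
\]
Consequently $|z_1|^4\le|z_1|^2\Re(\bar z_1\zeta')+CLe^{2y}\mathfrak e$. We integrate this against $g(y-s)$, move the derivative off $\zeta$, and apply the Cauchy--Schwarz inequality. The result is
\[
(|z_1|^4)_g\les L^2(K+n)_g+L(e^{2y}\mathfrak e)_g.
\]
Now $n^2\les|z_1|^4+\cQ$, and $\lan(e^{2y}\mathfrak e)_g\ran\les_*\int\mathfrak e\,dy$ is negligible. So \eqref{tail} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{vir}}
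For $\eta>0$ we have $n^2\le n^3/(\eta\cE)+\eta\cE n$. By Lemmas \ref{G2} and \ref{cf},
\[
\Theta\le\frac\Xi\eta+C\eta L^2\Gamma\le\frac C\eta\dot G_2+\frac C{p\eta}(\Gamma+\Theta)+C\eta L^2\Gamma.
\]
Choose $\eta=c_1L^{-2}$ with $c_1$ small, and then $p=\lceil C_1L^2\rceil$ with $C_1$ large. Lemma \ref{G1} now gives
\[
\tfrac12\Gamma\le\dot G_1+C_2L^2\dot G_2
\]
for an absolute constant $C_2$. Integrating in time and using Lemma \ref{err}, we find $\int_I\Gamma\,dt\les_*B^{7/4}$. By Lemma \ref{cf} and the monotonicity of $\cE$,
\begin{equation}\label{final}
\int_I\int\cE(y)^pe^{-2y}n^2\,dydt\les_*B^{7/4}.
\end{equation}

Let $0<\varepsilon<1$. At each time, the integral of $n$ over the set $\{y:\cE(y)\le\varepsilon\}$ is at most $2\varepsilon$. So this set contributes $O(\varepsilon b^2)$ to $\|\tp\|_{L^4}^4=\int e^{-2y}n^2dy$. On its complement we use \eqref{final}. Replacing $\tp$ by $\psi$ costs $O(\int\mathfrak e\,dy)$. Thus
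\[
S_I\les\varepsilon B^2+\varepsilon^{-p}\ell^{Cp}B^{7/4}.
\]
On the other hand, $B^2\les\ell^2+\ell S_I$ by Lemma \ref{basic}. With $\varepsilon$ a small multiple of $1/\ell$, we get $B^2\les_*B^{7/4}$, and so $B\les_*1$. Finally $S_I\les EB^2\le\ell^{Cp}\le\ell^{CL^2}$. \qed

\section{Proof of the main results}

We use the following consequence of the Cauchy theory for \eqref{sys}. Suppose that $\psi_n(0)\to\psi(0)$ in $L^2$, and that the solutions $\psi_n$ are global with bounded $L^4L^4$ norms. Then $\psi_n\to\psi$ on compact subintervals of the lifespan of $\psi$. Hence $\psi$ is global and scatters, and $S(\psi)\le\liminf S(\psi_n)$. By Fatou's lemma, the same inequality holds for $\cA_\R$.

\begin{proof}[Proof of Theorem \ref{Tm}]
If $E\le c(1+m)^{1/3}$, then $S_I\les E^2$ by Lemma \ref{basic}. Otherwise $E\gtrsim1$ and $\ell\les(2+E)^3$, and Proposition \ref{vir} gives the stated bound for $S_I$. Both bounds are uniform over compact subintervals $I$ of the lifespan. By Lemma \ref{basic} the solution is global, and it scatters.

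Classical data are dense among $m$-equivariant data in $\dot H^1$, and $\psi(0)\in L^2$ depends continuously on $u_0$ \cite[Section 2]{BIKT3}. So the bound extends to all the solutions in Theorem \ref{old}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T0}]
Every $\psi(0)\in C_c^\infty(0,\infty)$ is the gauge field of a classical radial datum, obtained by integrating the frame from infinity. For such data, \eqref{dict} and Lemma \ref{szego} give
\begin{equation}\label{two}
\cA_I\le4\pi\big(e^{E/8\pi}-1\big),\qquad\cA_I\les e^{E/8\pi-\sigma(\psi(0))/32}.
\end{equation}
Since $\ell\les1+E$, Lemma \ref{AS} bounds $S_I$ in terms of $E$ alone. So these solutions are global.

The functional $\sigma$ is continuous on $L^2$. By density, every $\psi(0)\in L^2$ therefore has a global scattering solution, which satisfies \eqref{two} with $I=\R$. By uniqueness and Lemma \ref{basic}, every classical radial solution is global. The first bound in \eqref{two} is \eqref{sharp}. The cases of equality follow from \eqref{values}.
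\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
For $m\ne0$, part i) follows from Theorem \ref{Tm}, because
\[
E^2(2+E)^{C\log^2(2+E)}\les\Phi(E).
\]
Let $m=0$. For $E\le c$ we use Lemma \ref{basic}. For $E\geq c$, we apply the second bound in \eqref{two} with each time $t$ as the initial time. Taking $\ell=C_*(2+\sup_{t\in\R}\sigma(\psi(t)))$, we obtain $\cA_\R\les e^{E/8\pi-c\ell}$. Since $\ell\les1+E$, Lemma \ref{AS} gives
\[
S(u)\les\ell^9e^{-c\ell}e^{E/8\pi}+(1+E)^{10}\les\Phi(E).
\]
This bound extends to $L^2$ data by density. Part ii) was proved in Section \ref{expl}.
\end{proof}

\end{document}
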